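# The secondary index theorem for flat bundles: Lott's conjecture holds exactly up to 4-torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lott constructed an analytic pushforward on the secondary K-theory of flat bundles and conjectured that it is the Becker–Gottlieb transfer. We compute the difference for every smooth bundle of closed manifolds over a compact base and all coefficients. It is an explicit characteristic class, killed by 4. It can have order exactly 4. So Lott's conjecture is true after inverting 2 and false integrally. The Transfer Index Conjecture of Bunke and Gepner is also false as stated.

## 1. Introduction

### The problem

As in [L], let $R$ be a right noetherian, right regular ring, and let $\rho:R\to\operatorname{End}(\mathbb C^n)$ make $\mathbb C^n$ a flat $R$-module. Lott's group $\overline K^0_R(M)$ is built from triples $(F,h,\alpha)$. Here $F$ is a local system of finitely generated $R$-modules, $h$ is a Hermitian metric on $F_{\mathbb C}=F\otimes_\rho\mathbb C^n$, and $\alpha\in\Omega^{\rm ev}(M)/\operatorname{im}d$.

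Its elements are combinations with $\sum n_i\,(c(F_i,h_i)-d\alpha_i)=0$, where $c$ is the odd characteristic form of [BL]. Short exact sequences give relations involving the finite-dimensional torsion form $T_f$. For such an element $x$, put $\operatorname{rk}x=\sum n_i\operatorname{rk}F_{i,\mathbb C}$.

Let $\pi:M\to B$ be a smooth bundle with closed connected fibre $Z$. The analytic pushforward is
$$\pi_!(F,h,\alpha)=\Big(H^*(Z;F),\ h^{L^2},\ \int_Z e(TZ,\nabla)\wedge\alpha-\mathcal T\Big),$$
where $\mathcal T$ is the Bismut–Lott torsion form.

Put $\mathbf H=\prod_{j\ge0}\Sigma^{2j+1}H\mathbb R$, and let $\mathcal F_R$ be the fibre of the Borel regulator $K(R)\to K(\mathbb C)\to\mathbf H$. Both $\overline K^0_R$ and $\mathcal F^0_R$ receive a map $a$ from $H^{\rm ev}(-;\mathbb R)$, and both map to $K(R)^0$. A *comparison map* is a natural homomorphism $\Phi:\overline K^0_R\to\mathcal F^0_R$ compatible with these maps.

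**Lott's conjecture** [L, Conjecture 1]. *There is a comparison map with $\Phi\circ\pi_!=\operatorname{tr}\circ\,\Phi$, where $\operatorname{tr}$ is the Becker–Gottlieb transfer.*

### Previous results

- Lott [L] proved that $\pi_!$ is independent of the geometric choices, and identified it when $B$ is a point. Bunke [Bu1] proved that it is functorial.
- Dwyer, Weiss and Williams [DWW] proved the conjectured identity after projection to $K(R)^0(B)$, which forgets the torsion form.
- For number rings, Bunke and Gepner [BuG] formulated the stronger Transfer Index Conjecture and tested it in special cases. Bunke and Tamme [BT] constructed a comparison map for number rings, leaving its compatibility with $\pi_!$ open.
- Real-valued comparisons of $\mathcal T$ with topological torsions are known under restrictions. One kind assumes a fibrewise Morse function [BiG, G], or unitary coefficients and a generalized Morse function satisfying transversality [PY]. The other assumes unipotent fibre cohomology, with trivial coefficients or, under further hypotheses, finite holonomy [PZZ2].

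### New results

For a real vector bundle $\xi$, put
$$J(\xi)=\frac12\sum_{k\ge1}\frac{(4k+1)!}{2^{4k}((2k)!)^2}\,\zeta'(-2k)\,\operatorname{ch}(\xi\otimes\mathbb C)^{[4k]}.$$
This is the Bismut–Goette class [BiG] in the normalization of [BL].

**Theorem A.** *For every $(R,\rho)$ there is a comparison map $\Phi$ with the following property. For every smooth bundle $\pi:M\to B$ with compact connected base and closed connected fibre $Z$, and every $x\in\overline K^0_R(M)$,*
$$\operatorname{tr}(\Phi x)-\Phi(\pi_!x)=\operatorname{rk}(x)\;a\Big(\int_Z e(TZ)\,J(TZ)\Big)\quad\text{in }\mathcal F^0_R(B).\tag{1}$$

No orientability, unitarity, unipotence or Morse hypothesis is needed. In particular, Lott's identity holds exactly if $\operatorname{rk}x=0$ or $\dim Z$ is odd.

**Theorem B.**

1. *The right side of (1) is killed by 4. Hence Lott's conjecture holds over compact bases after inverting 2.*
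2. *For $R=\mathbb Z\subset\mathbb C$ there is a linear $S^8$-bundle over $S^8$ on which Lott's identity fails for every comparison map. The Transfer Index Conjecture [BuG, Conjecture 5.3] is also false.*
3. *For the associated $\mathbb{RP}^8$-bundle and the trivial local system, the right side of (1) has order exactly 4.*

The main step is a uniqueness theorem. A *bundle over $X$* is a smooth bundle $E\to B$ whose fibres are compact manifolds, possibly with boundary, together with a map $f:E\to X$. Corners in fibres are smoothed. Bases are compact manifolds, possibly with corners; by thickening, we also allow finite complexes. For a cohomology theory $h$, let $\tilde h^0(B)\subset h^0(B)$ be the natural direct summand of classes vanishing on points.

**Theorem C.** *Let $X$ be a space and $h$ any generalized cohomology theory. Suppose that $\Delta(E,f)\in\tilde h^0(B)$ is defined for bundles over $X$ and satisfies:*

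- **(N)** *It is natural under pullback, and invariant under isomorphism and under homotopy of $f$.*
- **(S)** $\Delta(E\times I)=\Delta(E)$.
- **(A)** *$\Delta(E_1\cup_{E_0}E_2)=\Delta(E_1)+\Delta(E_2)-\Delta(E_0)$ when $E_0$ is a codimension-zero subbundle of both vertical boundaries.*
- **(D)** *It vanishes on composites $D(\xi)\to\tilde B\to B$ of a linear disc bundle and a finite covering.*

*Then $\Delta=0$.*

The axiomatic strategy is inspired by Igusa [I], who treats real-valued invariants of unipotent bundles. Formula (1), like Lott's conjecture, sees real cohomology classes only modulo the regulator image of $K(R)^{-1}(B)$. We do not treat Lott's $\overline L$-groups.

## 2. Results used

**Torsion forms.** The following hold modulo exact forms.

**(T1)** [BL, Proposition 3.28]. For fibre products with product data,
$$\mathcal T(Z_1\times Z_2,F_1\boxtimes F_2)=\chi(Z_1)\operatorname{rk}(F_1)\,\mathcal T(Z_2,F_2)+\chi(Z_2)\operatorname{rk}(F_2)\,\mathcal T(Z_1,F_1).$$

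**(T2)** [BL, Bu2, BiG]. For a linear sphere bundle $S(\xi)$ with round fibres and trivial coefficients, $\mathcal T$ is closed. Its positive-degree class is $2J(\xi)$ if $\operatorname{rk}\xi$ is even, and $0$ if $\operatorname{rk}\xi$ is odd. The nonorientable case follows by passing to a double cover of the base.

**(T3)** [PZZ1, Theorem 0.1]. Let a bundle with closed fibres be the union of two subbundles overlapping in a collar of a hypersurface, with product data on the collar. For any flat complex bundle with metric,
$$\mathcal T-\mathcal T_1-\mathcal T_2+\mathcal T_{12}+T_f(\mathrm{MV})=0.$$
Here $\mathcal T_1,\mathcal T_2,\mathcal T_{12}$ are the torsion forms of the two pieces and the collar, with absolute boundary conditions. The Mayer–Vietoris sequence MV carries the $L^2$-metrics.

**Transfers.** The transfer is natural, fibre homotopy invariant and additive under gluing [BeG, BS]. For a finite covering, it is summation over the sheets using the infinite loop structure [A2, Chapter 4].

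**Waldhausen's theorem.** Let $N$ be a compact connected codimension-zero submanifold of Euclidean space. Put $\Lambda=\mathbb S[\Omega N]$ and $\mathcal G=BGL_\infty(\Lambda)$, so that $\mathcal G^+$ is the zero component $A(N)_0$ of Waldhausen's $A(N)$. A retractive space $Y$ over $N$ has a suspension $\Sigma_NY$ and an associated $\Lambda$-module $\Sigma^\infty_NY$.

A *partition* is a compact codimension-zero submanifold $P\subset N\times I$ that contains $N\times0$, misses $N\times1$, and is standard near $\partial N\times I$. It is a retractive space over $N$. Let $P^m_k(N)$ be the space of partitions obtainable from a collar with $k$ trivial $m$-handles by isotopies and by adding and removing $h$-cobordisms. Put
$$\mathcal P=\operatorname*{hocolim}_{k,m,n}P^m_k(N\times I^n).$$
The three stabilizations add a trivial handle, multiply by an interval, and form $\Sigma_NP$ by gluing thickened copies of $N$ to the two ends of $P\times I$. The assignment $P\mapsto\Sigma^{-m}\Sigma^\infty_NP$ defines a map $\mathcal P\to\mathcal G$.

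Waldhausen's manifold approach [W1], together with [W2] (see also [WJR]), gives the following.

**(W1)** $\mathcal P$ is the homotopy pullback of $\mathcal P^+\to\mathcal G^+\leftarrow\mathcal G$. The common fibre of $\mathcal P\to\mathcal G$ and $\mathcal P^+\to\mathcal G^+$ is the stable smooth $h$-cobordism space of $N$.

**(W2)** The stabilization map $A(N)\to A^S(N)\simeq Q(N_+)$ is left inverse to the unit. Its composite with $\mathcal P^+\to A(N)_0$ is an equivalence onto $Q(N_+)_0$.

## 3. Virtual metrics and the comparison map

We build the regulator from characteristic forms, following the idea of [BT]. Let $\mathcal V(S)$ be the symmetric monoidal groupoid of flat complex bundles with metric on $S$. Let $\mathcal Z(S)$ be the group of closed real odd forms. The additive map $c$ induces an $E_\infty$-map
$$\coprod_n BGL_n(\mathbb C)^\delta\simeq|\mathcal V(\Delta^\bullet)|\longrightarrow|\mathcal Z(\Delta^\bullet)|\simeq\Omega^\infty\mathbf H.$$
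The first equivalence is the contractibility of the choice of metric, and the second is de Rham's theorem. Group completion gives the Borel regulator $\beta:K(\mathbb C)\to\mathbf H$. We also write $\beta$ for its composite with $\rho_*$. Since $R$ is regular, we may define $K(R)$ using all finitely generated modules.

A closed odd form on $B$ defines a map $B\to\Omega^\infty\mathbf H$ by restriction to smooth singular simplices. Let $y$ be a map from $B$ to $\Omega^\infty K(R)$ or $\Omega^\infty K(\mathbb C)$. A *virtual metric* on $y$ is a closed odd form $\omega$, its *curvature*, together with a homotopy class of paths from $\beta y$ to $\omega$.

Virtual metrics form a torsor $\operatorname{Met}(y)$ under the real vector space $\Omega^{\rm ev}(B)/\operatorname{im}d$. A form $\alpha$ acts by appending the path given by $\omega+d(t\alpha)$ on $B\times I$. By the definition of a homotopy fibre, $\mathcal F^0_R(B)$ consists of isomorphism classes of pairs $(y,\mu)$ with $\mu\in\operatorname{Met}(y)$ of curvature zero. Our sign convention is $a(\alpha)=(0,-\alpha)$.

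By construction, a metric $h$ gives an element $[h]\in\operatorname{Met}(F)$ of curvature $c(F,h)$. For a finite covering $p$, summation over the sheets in $\mathcal V$ and $\mathcal Z$ is direct image. Therefore, also for formal differences, if $c(F,h)=d\alpha$ then
$$\operatorname{tr}_p\,(F,[h]-\alpha)=(p_*F,[p_*h]-p_*\alpha).\tag{2}$$

A local system $C$ of perfect complexes defines a map to K-theory. A cofibre sequence $C'\to C\to C''$ gives a path, and hence an isomorphism
$$\operatorname{Met}(C)\cong\operatorname{Met}(C')+\operatorname{Met}(C''),\tag{3}$$
where $+$ is the sum of torsors. By the $S_\bullet$-construction, these isomorphisms are associative for filtrations and commutative for direct sums. Sign ambiguities do not matter, because a finite-order automorphism of a torsor under a real vector space is trivial. The Postnikov filtration identifies $\operatorname{Met}(C)$ with $\sum(-1)^i\operatorname{Met}(H^iC)$.

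**Lemma 3.1.** *Under these identifications, (3) is the isomorphism defined by the long exact cohomology sequence.*

*Proof.* We may work over $\mathbb C$. Induct on the total rank of the cohomology. Rotating the cofibre sequence changes the discrepancy between the two isomorphisms at most by a sign. So assume the first nonzero term of the long exact sequence is $H=H^iC'$.

Then $H$ injects into $H^iC$, and $C$ has no lower cohomology. By associativity for $H[-i]\to C'\to C$ and for $H[-i]\to(H^iC)[-i]\to C$, the discrepancy equals that of
$$C'/H[-i]\to C/H[-i]\to C''.$$
The long exact sequence of this is the old one with $H$ cancelled. ∎

**Lemma 3.2.** *For an exact sequence $F^\bullet$ of flat complex bundles with metrics, $\sum(-1)^i[h^i]=T_f$ in $\operatorname{Met}(0)$.*

*Proof.* Both sides have the same curvature, so their difference is a real cohomology class. It is natural, hence independent of the metrics. It is therefore pulled back from $BG^\delta$, where $G$ is the automorphism group of an exact sequence of vector spaces.

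If $Z^i$ are the spaces of cycles, then $G=G_0\ltimes U$, with $G_0=\prod GL(Z^i)$ and $U=\bigoplus\operatorname{Hom}(Z^{i+1},Z^i)$. The central element $(2^{-i})_i$ of $G_0$ acts on $H_q(U;\mathbb Q)=\Lambda^q_{\mathbb Q}U$ by $2^q$. Hence $H_*(G_0;H_q(U;\mathbb Q))=0$ for $q>0$, and $BG_0^\delta\to BG^\delta$ is a rational homology equivalence.

It thus suffices to treat sequences that split as flat bundles with metric. For these both sides vanish [BL, Appendix I]. ∎

Define
$$\Phi(F,h,\alpha)=(F,[h]-\alpha).$$
By Lemma 3.2 this respects Lott's relations $\alpha_2=\alpha_1+\alpha_3+T_f$. It is therefore a comparison map.

## 4. The analytic index for fibres with boundary

Fix a connected manifold $X$ and $x\in\overline K^0_R(X)$. Represent $x$ by $(F,h,\alpha)$, where $F$ is a formal difference and $c(F,h)=d\alpha$. For a bundle $(p:E\to B,\ f)$ over $X$, put
$$C(E)=Rp_*f^*F,\qquad L(E)=\operatorname{Met}(C(E))/H^0(B;\mathbb R).$$
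If the fibres are closed, define
$$q(E)=[h^{L^2}]+\mathcal T-\int_{E/B}e\wedge f^*\alpha\ \in L(E).$$
It has curvature zero, since $d\mathcal T=\int e\wedge f^*c(F,h)-c(H,h^{L^2})$. Naturality over $B\times I$ then shows that it is independent of the geometry and invariant under homotopies of $f$. The pair $(C(E),q(E))$ represents the reduced part of $\Phi(p_!f^*x)$.

We extend $q$ using Igusa's doubling formulas [I]. These divide by 2, which is legitimate in the torsors $L(E)$ but not in $\mathcal F_R^0$. We must therefore check that the identifications between the torsors are consistent.

Let $\{E_i\}_{i\in\mathcal I}$ be a finite poset of subbundles of a bundle over $X$. A *pattern* is an $\mathcal I^{\rm op}$-diagram $K$ of finite complexes. Let $E_K$ be the homotopy colimit of the $E_i$ weighted by $K$, that is, the space glued from the pieces $K_i\times E_i$. Unions, doubles and products with finite complexes have this form.

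**Lemma 4.1.** *Consider isomorphisms between integer combinations of the $L(E_K)$ that are composed of equivalences of patterns, Mayer–Vietoris isomorphisms for pushouts of patterns, and Künneth isomorphisms for products with spheres. Any two with the same source and target agree.*

*Proof.* The functor $K\mapsto C(E_K)$ factors, via $K\mapsto C_*(K;\mathbb Z)$, through an exact contravariant functor on $\mathcal D=\operatorname{Fun}(\mathcal I^{\rm op},\operatorname{Perf}\mathbb Z)$. All the listed isomorphisms come from paths in $K(\mathcal D)$. By the additivity theorem, $K(\mathcal D)\simeq K(\mathbb Z)^{\mathcal I}$. So two such isomorphisms differ by the image of an element of the finite group $K_1(\mathcal D)=\{\pm1\}^{\mathcal I}$ in a real vector space. ∎

We may thus add and subtract identities among the $q(E_K)$ as usual. For closed fibres, (T1) gives
$$q(E\times S^n)=\chi(S^n)\,q(E).\tag{4}$$

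Let $\partial E$ denote the vertical boundary and $DE$ the fibrewise double, mapped to $X$ through the fold. By Lemmas 3.1 and 3.2, (T3) says exactly that $[h^{L^2}]+\mathcal T$ satisfies inclusion–exclusion. Suppose $\partial E_1=\partial E_2$, and apply this to $E_1\cup E_2$, $DE_1$ and $DE_2$. The terms with boundary cancel, as do the local integrals involving $\alpha$. We obtain
$$2q(E_1\cup E_2)=q(DE_1)+q(DE_2).$$

For fibres with boundary, define
$$q(E)=\tfrac12\big(q(DE)+q(\partial E)\big)\in L(E).$$
This has curvature zero and extends the previous definition. The last identity becomes
$$q(E_1\cup_SE_2)=q(E_1)+q(E_2)-q(S)\qquad\text{if }S=\partial E_1=\partial E_2.\tag{5}$$

**Proposition 4.2.** *The invariant $q$ satisfies (S) and (A). Moreover, let $p:\tilde B\to B$ be a finite covering, $\xi$ a vector bundle on $\tilde B$, and $g:\tilde B\to X$ a map. Then*
$$q(D(\xi))=[p_*g^*h]-p_*g^*\alpha+\operatorname{rk}(x)\,p_*J(\xi).\tag{6}$$

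*Proof.* **(S).** By (4) and the definition, $q(E\times S^1)=0$ for all $E$, and $q(E\times D^2)=q(E)$ for closed fibres. Apply (5) to
$$D(E\times I)=(E\times S^1)\cup(\partial E\times D^2).$$
This gives $q(D(E\times I))=q(\partial E)$. Since $\partial(E\times I)=DE$, (S) follows.

**(A).** Write $E=E_1\cup_{E_0}E_2$, $S=\partial E_0$ and $\partial E_i=E_0\cup_SA_i$. Then $\partial E=A_1\cup_SA_2$, so (5) gives
$$q(\partial E)-q(\partial E_1)-q(\partial E_2)=q(S)-2q(E_0)=-q(DE_0).$$
Let $W_i=E_i\cup_{A_i}E_i$, with boundary $DE_0$. Then $DE=W_1\cup W_2$ and $DE_i=W_i\cup(E_0\times I)$. By (5) and (S),
$$q(DE)-q(DE_1)-q(DE_2)=q(DE_0)-2q(E_0).$$
Add the two equations and divide by 2. Lemma 4.1 applies here with the poset $\{S,E_0,A_1,A_2,E_1,E_2\}$, and in (S) with $\{\partial E,E\}$.

**Formula (6).** By (S), assume $\operatorname{rk}\xi\ge2$. The double and boundary of $D(\xi)$ are $S(\xi\oplus\mathbb R)$ and $S(\xi)$. Each has complex cohomology $p_*g^*F_{\mathbb C}$ in degree zero and $p_*(g^*F_{\mathbb C}\otimes o(\xi))$ in top degree. The $L^2$-metrics are constant multiples of those induced by $h$.

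Constant rescaling changes $[h]$ only in degree zero, since $\operatorname{Tr}(h^{-1}\nabla h)^{2j}=0$ for $j>0$. So the top-degree terms cancel through the Mayer–Vietoris connecting isomorphism, and the degree-zero terms average to $[p_*g^*h]$.

The Euler characteristics of the two spheres add up to 2, which gives the term $-p_*g^*\alpha$. By (T1), with one fibre a point, and (T2), the two torsion classes add up to $2\operatorname{rk}(x)\,p_*J(\xi)$ in positive degrees. ∎

## 5. Proof of Theorem C

We use the following observation twice.

$(*)$ *Let $Y'\to Y$ be an integral homology equivalence. Suppose that compatible classes in $h^0$ are given on all finite complexes mapping to $Y$, and that they vanish on those mapping through $Y'$. Then they all vanish.*

Indeed, $\Sigma^\infty_+Y'\simeq\Sigma^\infty_+Y$. Given a finite complex $B\to Y$, compactness provides finite subcomplexes $B'\subset Y'$ and $B''\subset Y$ such that $B\to B''$ factors stably through $B'\to B''$.

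### Step 1. Reduction to framed bundles

Call a bundle *framed* if its vertical tangent bundle is stably trivialized. Let $(M,f_0)$ be a bundle over $X$. By (A), we may assume $M$ is connected. Choose a Euclidean regular neighbourhood $N$ of $M$, with retraction $r$, and put $\tau=r^*T^vM$.

For a bundle $(E,f)$ over $N$, put
$$\Delta'(E,f)=\Delta(D(f^*\tau),\,f_0rf).$$
This satisfies (N), (S) and (A), and it vanishes on finite coverings by (D). If $\nu\oplus T^vM$ is trivial, then $D(\nu)$ is framed and $\Delta'(D(\nu))=\Delta(M\times D^n)=\Delta(M)$.

It therefore suffices to show that $\Delta'$ vanishes on framed bundles over $N$. We now write $\Delta$ for $\Delta'$. It vanishes on bundles pulled back from a point.

### Step 2. Homotopy pushouts

We need a standard consequence of general position.

**(E)** *After multiplying source and target by cubes, any fibrewise map $V\to W$ of framed bundles is homotopic to a fibrewise codimension-zero embedding that respects the framings.*

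To see this, embed $V$ in $W\times I^n$ with $n$ large. The framings stably trivialize the normal bundle. Its rank is in the stable range, so they trivialize it. Now take a tubular neighbourhood. The argument works relative to a region where the map is already such an embedding. Applied over $B\times I$, it shows that the embedding is stably unique up to isotopy.

Consider a diagram $E_1\leftarrow E_0\to E_2$ of framed bundles and fibrewise maps over $N$, up to specified homotopies. By (E), after stabilization we can embed $E_0$ with codimension zero in a face of each $\partial E_i$. Gluing along a collar produces a framed bundle $E$ over $N$ that models the homotopy pushout, and
$$\Delta(E)=\Delta(E_1)+\Delta(E_2)-\Delta(E_0).\tag{7}$$

Let $Y=(Y_b)_{b\in B}$ be a family of finite retractive spaces over $N$. A *smoothing* of $Y$ is a framed bundle $E$ with a fibre homotopy equivalence $E\simeq Y$ over $N$. By (7), a smoothing of $Y$ gives one of $\Sigma_NY$, with invariant $-\Delta(E)$. Likewise, the cofibre of a map of smoothed families has a smoothing whose invariant is the difference of theirs.

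We will prove that $\Delta$ vanishes on every smoothing. This suffices, since $E\sqcup(B\times N)$ is retractive for every $E$.

### Step 3. Families of partitions

For a family $P$ in $P^m_k(N\times I^n)$, consider $(-1)^m\Delta(P)$. By (S) and (A), it is unchanged by the three stabilizations. It thus defines compatible classes on finite complexes mapping to $\mathcal P$.

Let $\mathcal C=\operatorname{hocolim}_k(N^k)_{h\Sigma_k}$, modelled by finite configurations in $N\times I^\infty$. A collar together with small balls around a configuration is a partition with trivial 0-handles. This defines $\mathcal C\to\mathcal P$.

By the Barratt–Priddy–Quillen–Segal theorem, $\mathcal C^+\simeq Q(N_+)_0$. The map $\mathcal C^+\to\mathcal G^+$ sends a finite set over $N$ to the corresponding free module, so it is the unit. By (W2), $\mathcal C\to\mathcal P$ is a homology equivalence.

Our classes vanish on $\mathcal C$, because $\Delta$ vanishes on finite coverings. By $(*)$, $\Delta(P)=0$ for every family in any $P^m_k(N\times I^n)$.

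### Step 4. Spherical families

Suppose $E$ smooths a family with $Y_b\simeq N\vee\bigvee^kS^m$. We show that $\Delta(E)=0$, stabilizing as necessary.

By (E), the section becomes a codimension-zero embedding $B\times N'\subset\partial E$, where $N'=N\times I^n$. By the relative form of (E), the retraction becomes an embedding $E\to B\times N'\times I$ that is standard near this subbundle. The union of its image with a collar of the bottom is a family of partitions $P$. It is obtained by gluing a constant bundle to $E$ along a constant bundle, so $\Delta(P)=\Delta(E)$.

On a single fibre, (E) embeds the standard partition with $k$ trivial $m$-handles into $P_b$ by an equivalence of retractive spaces. By stable uniqueness, the resulting embedding in $N'\times I$ is isotopic to the standard one. After stabilization the spines have codimension at least three, so the region between the two partitions is an $h$-cobordism. Hence $P$ is a family in $P^m_k$, and Step 3 applies.

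### Step 5. Resolutions in families

A family of modules need not receive a surjection from a family of finitely generated free modules. We show that it does after an acyclic change of base. The shear used below is a device of Quillen [Q].

Let $\mathsf M=\coprod_nBGL_n(\Lambda)$, an $E_\infty$-monoid under direct sum. Its telescope is $\mathsf M_\infty=\mathbb Z\times\mathcal G$. The map $\mathsf M_\infty\to\mathsf M^{\rm gp}=\mathbb Z\times\mathcal G^+$ is $\mathsf M$-equivariant and acyclic.

Let $V$ be a $\Lambda$-module with $\pi_0V$ finitely generated. Let $\mathsf X=\mathsf X(V)$ be the space of pairs $(Q,u)$, where $Q$ is finitely generated free and $u:Q\to V$ is surjective on $\pi_0$. The monoid $\mathsf M$ acts by adding summands on which $u$ is zero. Let $\mathsf X_\infty(V)$ be the telescope under adding $(\Lambda,0)$.

**Lemma 5.1.** *The forgetful map $\mathsf X_\infty(V)\to\mathsf M^{\rm gp}$ is acyclic.*

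*Proof.* Write $\otimes_{\mathsf M}$ for the two-sided bar construction, and put $T=\mathsf X\otimes_{\mathsf M}*$. Lifting each of two surjections through the other gives
$$(Q\oplus Q',(u,0))\simeq(Q\oplus Q',(u,u'))\simeq(Q\oplus Q',(0,u')).\tag{8}$$
So $T$ is connected. Direct sum induces a homotopy associative and commutative product $\mu:T\times T\to T$.

The shear of $Q\oplus Q$ gives an equivalence $(Q\oplus Q,(u,u))\simeq(Q\oplus Q,(u,0))$. It is defined for all maps $u$, is natural in $Q$ and $V$, and is compatible with direct sums. Hence $\mu\circ\mathrm{diag}$ is homotopic to the composite
$$T\longrightarrow T\times(\mathsf M\otimes_{\mathsf M}*)\longrightarrow T$$
of $(\mathrm{id},\text{forget})$ and direct sum. Since $\mathsf M\otimes_{\mathsf M}*$ is contractible, $\mu\circ\mathrm{diag}\simeq\mathrm{id}$.

Suppose $H=H_j(T;\mathbb Z)$ is the first nonzero reduced homology group. Then $H_j(T\times T)=H\oplus H$, and commutativity gives $\mu_*=(t,t)$ for some endomorphism $t$. Associativity gives $t^2=t$, and $\mu\circ\mathrm{diag}\simeq\mathrm{id}$ gives $2t=1$. Thus $t=2t^2=2t$, so $t=0$ and $H=0$. This contradiction shows that $T$ is acyclic.

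The space $\mathsf X\otimes_{\mathsf M}\mathsf M^{\rm gp}$ is a principal $\mathsf M^{\rm gp}$-bundle over $T$, trivialized by the forgetful map. So our map factors as
$$\mathsf X_\infty=\mathsf X\otimes_{\mathsf M}\mathsf M_\infty\longrightarrow\mathsf X\otimes_{\mathsf M}\mathsf M^{\rm gp}\simeq T\times\mathsf M^{\rm gp}\longrightarrow\mathsf M^{\rm gp}.$$
The first arrow is a realization of acyclic maps, hence acyclic. The second is acyclic because $T$ is. ∎

### Step 6. Induction

Let $E$ smooth $Y$, with $B$ connected. Suppose $\Sigma^\infty_NY_b$ has a finite cell structure with cells in dimensions $s,\dots,s+\ell$. We prove that $\Delta(E)=0$ by induction on $\ell$, for all bases at once.

If $\ell=0$, a high suspension of $Y_b$ has the form $N\vee\bigvee^kS^m$, and Step 4 applies.

Let $\ell>0$ and put $V_b=\Sigma^{-s}\Sigma^\infty_NY_b$. The construction of Step 5 is functorial for equivalences of $V$. So there is a fibration $\mathcal B\to B$ with fibres
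$$\operatorname{hofib}_0\big(\mathsf X_\infty(V_b)\to\mathsf M^{\rm gp}\big).$$
By Lemma 5.1 it is a homology equivalence. By $(*)$, we may replace $B$ by a finite connected complex mapping to $\mathcal B$.

We then have a family $Q$ of finitely generated free modules and a fibrewise $\pi_0$-surjection $u:Q\to V$. Moreover, the classifying map $B\to\mathcal G$ of $Q$ is null in $\mathcal G^+$. By (W1), it lifts to $\mathcal P$. After adding constant free summands to $Q$, we therefore have $\Sigma^mQ\simeq\Sigma^\infty_NP$ for a family of partitions $P$. By Step 3, $\Delta(P)=0$.

The base and the fibres are finite, so a suspension of $u$ is realized by a map of families $\Sigma^i_NP\to\Sigma^j_NY$. By Step 2, its cofibre $Y'$ has a smoothing $E'$ with $\Delta(E')=\pm\Delta(E)$.

By (8), after adding enough free summands, $u$ is equivalent on one fibre to the inclusion of the bottom skeleton plus a zero map. So, up to suspension, $\Sigma^\infty_NY'_b$ has cells only in dimensions $s+1,\dots,s+\ell$. By induction, $\Delta(E')=0$. This proves Theorem C. ∎

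## 6. Proof of Theorem A

Take $X=M$ and $h=\mathcal F_R$. For a bundle $(E,f)$ over $X$, let $\Delta(E,f)$ be the reduced part of
$$\operatorname{tr}(f^*\Phi x)-(C(E),q(E))-\operatorname{rk}(x)\operatorname{tr}\big(a(J(T^vE))\big).$$

Each of the three terms satisfies (N), (S) and (A). For the middle term this is Proposition 4.2. For the others it follows from the properties of the transfer and the stability of $J$.

For a disc bundle over a finite covering $p$, equations (2) and (6) identify the reduced part of $(C(E),q(E))$ with that of
$$\operatorname{tr}_p(g^*\Phi x)-\operatorname{rk}(x)\,a(p_*J(\xi)).$$
So (D) holds, and Theorem C gives $\Delta=0$.

Now take $E=M$ and $f=\mathrm{id}$. The transfer commutes with $a$, and in real cohomology it is $\int_Ze(TZ)\cup(-)$. This proves the reduced part of (1).

Over a point of $B$, the right side of (1) vanishes. Both $\operatorname{tr}$ and $\pi_!$ are then $\chi(Z)$ times restriction to a point of $Z$. For $\pi_!$ this is [L, Proposition 11]. So the left side vanishes too. ∎

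## 7. Proof of Theorem B

### Part 1

Let $\xi$ be a real vector bundle of positive rank on $M$. Let $x_0$ be the restriction of $x$ to a point. Apply Theorem A to $p:S(\xi\otimes\mathbb C)\to M$ and the constant class $x_0$.

This bundle has a nowhere vanishing vertical vector field, so its transfer and its vertical Euler class vanish. Hence $\Phi(p_!x_0)=0$. The cohomology local systems and their metrics are constant. By (T1) and (T2), the reduced part of $\Phi(p_!x_0)$ is
$$-\operatorname{rk}(x)\,a(2J(\xi\oplus\xi))=-4\operatorname{rk}(x)\,a(J(\xi)).$$
So this class is zero. Take $\xi=TZ\oplus\mathbb R$ and apply the transfer of $\pi$. ∎

### Part 2

This part does not use Theorem A. Let $\xi$ be the octonionic Hopf bundle, of real rank 8 over $S^8$. Its stable spherical fibration is a generator $\sigma\in\pi_7^s$. Let $\eta\in\pi_1^s$ be the Hopf map, and let $\pi:M=S(\xi\oplus\mathbb R)\to S^8$.

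**Lemma 7.1.** *In stable cohomotopy, $\operatorname{tr}(1)=2+\eta\sigma\in\pi^0(S^8)=\mathbb Z\oplus\pi^s_8$.*

*Proof.* The class $\operatorname{tr}(1)$ is the fibrewise trace of the identity of $\Sigma^\infty_+M\simeq S^0\vee S^\xi$. The trace of the identity of an invertible object $L$ is the symmetry of $L\otimes L$. In a Picard spectrum, this symmetry is $\eta\cdot[L]$. The class of $S^\xi$ has components $8$ and $\sigma$. So its trace is $1+\eta\sigma$. ∎

**Lemma 7.2.** *Let $\mathcal F\to K(\mathbb Z)$ be a map of spectra with $\pi_9\mathcal F$ torsion. If $u\in\pi_0\mathcal F$ maps to $1$, then $u\eta\sigma\ne0$ in $\pi_8\mathcal F$.*

*Proof.* Let $\tilde\eta\in\pi_2(\mathbb S;\mathbb Q/\mathbb Z)$ have Bockstein $\eta$. By hypothesis, the Bockstein $\pi_9(\mathcal F;\mathbb Q/\mathbb Z)\to\pi_8\mathcal F$ is injective. So it suffices to show that $\sigma\tilde\eta$ has nonzero image in $\pi_9(K(\mathbb Z);\mathbb Q/\mathbb Z)$.

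Complete $KO$ and $KU$ at 2, let $c$ now denote complexification, and put
$$\mathsf j=\operatorname{fib}(\psi^3-1:KO\to KO),\qquad \mathsf Y=\operatorname{fib}(c(\psi^3-1):KO\to KU).$$

The natural map $K(\mathbb Z)\to KO$ lifts to $\mathsf Y$, as in Bökstedt's model of $K(\mathbb Z)$ [Bö]. Indeed, $L_{K(1)}K(\mathbb C)\simeq KU$ by Suslin's theorem [S]. A field automorphism of $\mathbb C$ that cubes the 2-power roots of unity acts on $KU$ as $\psi^3$, and it fixes $\mathbb Z$.

The map $\pi_0\mathsf Y\to\pi_0KO$ is injective, since $\pi_1KU=0$. So $\mathbb S\to K(\mathbb Z)\to\mathsf Y$ agrees with $\mathbb S\to\mathsf j\to\mathsf Y$.

Write $\partial$ for the connecting maps of these fibre sequences. By Adams [A1], $\sigma$ maps to $\partial b\in\pi_7\mathsf j$ for a generator $b\in\pi_8KO$. Thus $\sigma\tilde\eta$ maps to $\partial(c(b)\tilde\eta)\in\pi_9(\mathsf Y;\mathbb Q/\mathbb Z)$.

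The class $c(b)$ generates $\pi_8KU$, and the complex $e$-invariant of $\eta$ is $1/2$ [A1]. Hence $c(b)\tilde\eta\ne0$ in $\pi_{10}(KU;\mathbb Q/\mathbb Z)$.

Finally, $\pi_{10}(KO;\mathbb Q/\mathbb Z)\cong\pi_9KO=\mathbb Z/2$, on which the automorphism $\psi^3$ is the identity. So $\partial$ is injective on $\pi_{10}(KU;\mathbb Q/\mathbb Z)$. ∎

By Borel's theorem [Bo], the regulator is injective on $K_9(\mathbb Z)\otimes\mathbb Q$. So $\pi_9\mathcal F_{\mathbb Z}$ is torsion.

Let $\mathbf 1=(\mathbb Z,h_{\rm std},0)$, and let $\Phi'$ be any comparison map. The cohomology of the fibres of $\pi$ is constant, with constant metrics, and the torsion class vanishes in positive degrees by (T2). So $\pi_!\mathbf 1$ is pulled back from a point, and hence so is $\Phi'(\pi_!\mathbf 1)$.

On the other hand, $\Phi'(\mathbf 1)$ is pulled back from some $u\in\pi_0\mathcal F_{\mathbb Z}$ that lifts $1$. By the two lemmas,
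$$\operatorname{tr}\Phi'(\mathbf 1)=2u+u\eta\sigma$$
is not pulled back from a point. So Lott's identity fails.

The Transfer Index Conjecture implies Lott's identity with $\mathcal F_{\mathbb Z}$ replaced by the fibre of $K(\mathbb Z)\to K(\mathbb Z)\wedge H\mathbb R$; see [BT, §1]. By Borel's theorem, $\pi_9$ of this fibre is also torsion. So the same example refutes that conjecture. ∎

### Part 3

By Theorem A and Part 2, the right side of (1) for $S(\xi\oplus\mathbb R)$ and $x=\mathbf 1$ is $u\eta\sigma\neq0$. This bundle is a fibrewise double cover of the projective bundle $P(\xi\oplus\mathbb R)$. So its class $\int_Ze(TZ)J(TZ)$ is twice that of the projective bundle. Twice the right side of (1) for the projective bundle is therefore nonzero. By Part 1, its order is exactly 4. ∎

## References

- [A1] J. F. Adams, *On the groups J(X), IV*, Topology 5 (1966).
- [A2] J. F. Adams, *Infinite Loop Spaces*, Ann. of Math. Studies 90 (1978).
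- [BeG] J. C. Becker, D. H. Gottlieb, *Transfer maps for fibrations and duality*, Compositio Math. 33 (1976).
- [BS] J. C. Becker, R. E. Schultz, *Axioms for bundle transfers and traces*, Math. Z. 227 (1998).
- [BiG] J.-M. Bismut, S. Goette, *Families torsion and Morse functions*, Astérisque 275 (2001).
- [BL] J.-M. Bismut, J. Lott, *Flat vector bundles, direct images and higher real analytic torsion*, J. Amer. Math. Soc. 8 (1995).
- [Bö] M. Bökstedt, *The rational homotopy type of $\Omega Wh^{\rm Diff}(*)$*, Lecture Notes in Math. 1051 (1984).
- [Bo] A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. École Norm. Sup. 7 (1974).
- [Bu1] U. Bunke, *On the functoriality of Lott's secondary analytic index*, arXiv:math/0003171.
- [Bu2] U. Bunke, *Higher analytic torsion of sphere bundles and continuous cohomology of $\mathrm{Diff}(S^{2n-1})$*, arXiv:math/9802100.
- [BuG] U. Bunke, D. Gepner, *Differential function spectra, the differential Becker–Gottlieb transfer, and applications to differential algebraic K-theory*, arXiv:1306.0247.
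- [BT] U. Bunke, G. Tamme, *Regulators and cycle maps in higher-dimensional differential algebraic K-theory*, arXiv:1209.6451.
- [DWW] W. Dwyer, M. Weiss, B. Williams, *A parametrized index theorem for the algebraic K-theory Euler class*, Acta Math. 190 (2003).
- [G] S. Goette, *Morse theory and higher torsion invariants I*, arXiv:math/0111222.
- [I] K. Igusa, *Axioms for higher torsion invariants of smooth bundles*, J. Topology 1 (2008).
- [L] J. Lott, *Secondary analytic indices*, arXiv:dg-ga/9503005.
- [PY] M. Puchol, J. Yan, *Generalized Morse functions, excision and higher torsions*, arXiv:2407.17100.
- [PZZ1] M. Puchol, Y. Zhang, J. Zhu, *Adiabatic limit, Witten deformation and analytic torsion forms*, arXiv:2009.13925.
- [PZZ2] M. Puchol, Y. Zhang, J. Zhu, *A comparison between the Bismut–Lott torsion and the Igusa–Klein torsion*, arXiv:2105.11985.
- [Q] D. Quillen, *Characteristic classes of representations*, Lecture Notes in Math. 551 (1976).
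- [S] A. Suslin, *On the K-theory of local fields*, J. Pure Appl. Algebra 34 (1984).
- [W1] F. Waldhausen, *Algebraic K-theory of spaces, a manifold approach*, CMS Conf. Proc. 2 (1982).
- [W2] F. Waldhausen, *Algebraic K-theory of spaces, concordance, and stable homotopy theory*, Ann. of Math. Studies 113 (1987).
- [WJR] F. Waldhausen, B. Jahren, J. Rognes, *Spaces of PL Manifolds and Categories of Simple Maps*, Ann. of Math. Studies 186 (2013).
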